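\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\ovt}{\,\overline{\otimes}\,}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\B}{\mathcal B}
\newcommand{\Lap}{\mathcal L}
\newcommand{\Av}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}

\title[Von Neumann equivalence and complex hyperbolic lattices]{Von Neumann equivalence rigidity for complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

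\begin{document}
\begin{abstract}
We prove that a countable group which is von Neumann equivalent to a lattice in the isometry group of complex hyperbolic $n$-space, $n\geq 3$, is itself such a lattice modulo a finite normal subgroup. No integrability or ergodicity is assumed. The index of a coupling is always the ratio of the covolumes, so $\ell^2$-Betti numbers are proportional and the index group is trivial. We also classify all embeddings between amplifications of the associated II$_1$ factors, and show that none of these factors embeds into a free group factor. These lattices have the Haagerup property. The role usually played by property (T) is taken by a Harnack inequality for the Green potential of a Gaussian deformation.
\end{abstract}
\maketitle

\section{Introduction}

A von Neumann coupling between countable groups $\Gamma$ and $\Lambda$ is a semi-finite von Neumann algebra $(\M,\Tr)$ with commuting trace-preserving actions of the two groups, and finite-trace projections $p_\Gamma$ and $p_\Lambda$ whose translates under the respective group sum to $1$. Its index is $[\Gamma:\Lambda]_\M=\Tr(p_\Gamma)/\Tr(p_\Lambda)$. Ishan, Peterson and Ruth \cite{IPR} introduced this notion, and call the groups von Neumann equivalent when a coupling exists. Abelian couplings give measure equivalence, while an isomorphism $L\Gamma\cong L\Lambda$ gives a coupling on $\B(\ell^2\Gamma)$. A rigidity theorem for von Neumann equivalence therefore contains rigidity theorems for both of the older relations.

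Lattices in simple Lie groups are the basic test case. Furman \cite{Fu99} determined the measure equivalence class of a higher rank lattice. For group factors, the recent preprint \cite{OAa} classifies the finite index bimodules between the factor of a property (T) lattice and an arbitrary group factor. At the other extreme, the free group factors are all isomorphic \cite{OAb}. Between these cases lie the real and complex hyperbolic lattices, which have the Haagerup property. Bader, Furman and Sauer \cite{BFS} proved measure equivalence rigidity for real hyperbolic lattices in dimension at least three, assuming that the coupling is integrable, and asked about the complex case. Integrable couplings of complex hyperbolic lattices are considered in the preprint \cite{Sa20}.

We treat arbitrary von Neumann couplings of complex hyperbolic lattices. \emph{Throughout, $G$ is the full isometry group of complex hyperbolic space of complex dimension $n\geq3$.} Lattices may be non-uniform and may have torsion.

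\begin{thm}\label{thm:main}
Let $\Gamma<G$ be a lattice, let $\Lambda$ be a countable group, and let $\M$ be a von Neumann coupling between them. Then there is a homomorphism $\rho:\Lambda\to G$ with finite kernel whose image is a lattice, and
\[
[\Gamma:\Lambda]_\M=|\ker\rho|\,\frac{\vol(G/\Gamma)}{\vol(G/\rho(\Lambda))}.
\]
\end{thm}

Every such $\Lambda$ is measure equivalent to $\Gamma$, so this describes the entire von Neumann equivalence class. It also settles Problems 1 and 6 of \cite{IPR} for these groups. Recall that $\mathcal I_{vNE}(L\Gamma)$ is the group of indices of factorial self-couplings of $L\Gamma$.

\begin{cor}\label{cor:betti}
In this situation $\beta_k^{(2)}(\Gamma)=[\Gamma:\Lambda]_\M\,\beta_k^{(2)}(\Lambda)$ for all $k$, and $\mathcal I_{vNE}(L\Gamma)=\{1\}$.
\end{cor}

Only one of the two fundamental domains needs to have finite trace in our main argument. We can therefore treat embeddings with no assumption on the index.

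\begin{thm}\label{thm:embed}
Let $\Gamma<G$ be a lattice, let $\Lambda<G$ be a discrete ICC subgroup, and let $L\Gamma\to(L\Lambda)^t$ be a unital embedding, where $0<t<\infty$. Then $\Lambda$ is a lattice and $t$ is an integer. As a representation of $\Gamma\times\Lambda$, the associated bimodule is a finite direct sum of representations induced from finite-dimensional representations of subgroups
\[
\{(\gamma,g\gamma g^{-1})\mid\gamma\in\Gamma\cap g^{-1}\Lambda g\},
\]
where $g\in G$ and $g\Gamma g^{-1}$ is commensurable with $\Lambda$.
\end{thm}

Taking $\Lambda$ to be a Schottky group shows that $L\Gamma$ does not embed into $L\mathbb F_2$. Taking $\Lambda=\Gamma$ and $t=1$ shows that every unital endomorphism of $L\Gamma$ is surjective. The two theorems together imply that if $L\Lambda\cong(L\Gamma)^t$ for a countable group $\Lambda$, then $t=1$ and $\Lambda\cong\Gamma$.

All of these results follow from the next one, a noncommutative form of what is called tautness in \cite{BFS}. Subcouplings are defined in Section~\ref{sec:couplings}.

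\begin{thm}\label{thm:taut}
Let $(\M,\alpha,\beta)$ be a subcoupling from $G$ to $G$. There is a unique projection-valued measure $E$ on $G$, with values in $\M$, such that $\alpha_g\beta_h(E(A))=E(hAg^{-1})$ for all $g,h\in G$ and all Borel sets $A\subset G$.
\end{thm}

The main difficulty is that a coupling might distort distances enormously on projections of very small trace. Property (T) is not available to exclude this, and we use the K\"ahler structure instead. A Gaussian deformation of the target produces a semi-finite algebra with an almost invariant projection, and we study the Green potential $\eta$ of that projection under the source group. One unit of flux passes through each level of the spectrum of $\eta$, while the Bochner formula makes $\eta$ pluriharmonic up to an error bounded in $L^2$. Pluriharmonicity bounds a certain Rayleigh quotient above by $(n+1)/2$. Away from the almost invariant projection, a spectral gap bounds it below by $n-1/4$. The flux must therefore jump directly from infinite to finite levels, and this jump is a uniformly integrable harmonic cocycle. Such a cocycle forces the coupling to preserve distances, up to an additive constant, with positive probability. This occupies Sections~\ref{sec:gap}--\ref{sec:overlap}. In Section~\ref{sec:taut} we construct a quantum isometry of the space of horospheres and prove that it is classical.

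Several ingredients have predecessors. Our use of the Bochner formula is motivated by \cite{CT89,DG05}. Gaussian deformations are a standard tool of Popa's deformation/rigidity theory, and were applied to these lattices in \cite{Si11}. Lemma~\ref{lem:AO} adapts Ozawa's argument \cite{Oz04}. Section~\ref{sec:taut} starts with a Patterson--Sullivan construction, and is an analogue of Sullivan's measurable rigidity theorem \cite{Su82}. The passage from self-couplings to an unknown group is Furman's \cite{Fu99}. Boundary projection-valued measures, heights, and commutation over a shared tensor leg also organize the proof in \cite{OAa}, although we use no result from that paper.

Our proof does not cover the complex hyperbolic plane or real hyperbolic spaces; see Section~\ref{sec:problems}.

\section{Preliminaries and notation}

Apart from ultraproducts, von Neumann algebras have separable predual. This is no restriction in Theorem~\ref{thm:main}, since one can pass to the algebra generated by the translates of $p_\Gamma$ and $p_\Lambda$.

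\subsection{Couplings of locally compact groups}\label{sec:couplings}

Let $\sigma$ be a continuous trace-preserving action of a unimodular group $H$ on $(\M,\Tr)$. A \emph{fundamental domain} is an equivariant unital normal embedding $L^\infty(H)\to\M$. It provides \emph{cutoffs}, that is, elements $b\in\M_+$ with $\int\sigma_h(b)\,dh=1$. As in \cite[Proposition 4.2]{IPR}, the formula $\tau_\sigma(x)=\Tr(b^{1/2}xb^{1/2})$ defines a faithful normal semi-finite trace on $\M^\sigma$ which does not depend on $b$, and
\begin{equation}\label{eq:unfold}
\Tr(x)=\tau_\sigma\Big(\int\sigma_h(x)\,dh\Big),\qquad x\in\M_+.
\end{equation}
We call $\tau_\sigma(1)$ the covolume.

\begin{defn}
A \emph{subcoupling} from $H_1$ to $H_2$ consists of commuting continuous trace-preserving actions $\alpha$ of $H_1$ and $\beta$ of $H_2$ on $(\M,\Tr)$, each with a fundamental domain, such that $\beta$ has finite covolume.
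\end{defn}

A subcoupling from a lattice $\Gamma<G$ to a discrete subgroup $\Lambda<G$ induces the subcoupling $(L^\infty(G\times G)\ovt\M)^{\Gamma\times\Lambda}$ from $G$ to $G$. Its covolumes are $\vol(G/\Lambda)\Tr(p_\Gamma)$ and $\vol(G/\Gamma)\Tr(p_\Lambda)$.

\subsection{Complex hyperbolic space and decay of coefficients}

We use the unit ball $\mathbb B\subset\mathbb C^n$, with boundary $S$ and metric
\[
\cosh d(z,w)=\frac{|1-\langle z,w\rangle|}{(1-|z|^2)^{1/2}(1-|w|^2)^{1/2}}.
\]
Its volume growth exponent is $Q=2n$. Let $G^0=PU(n,1)$ be the identity component of $G$, let $K$ be the stabilizer of $0$, and put $|g|=d(0,g0)$. We write $\Av_r$ for the $K$-bi-invariant average over $\{|g|=r\}$.

Let $X_1,\dots,X_{2n}$ be an orthonormal basis of the infinitesimal transvections at $0$. A $K$-fixed vector $\eta$ in a unitary representation $\pi$ gives a function $\eta(g0)=\pi(g)\eta$ on $\mathbb B$. We put $\Lap=-\sum X_i^2$ and $\|\nabla\eta\|^2=\sum\|X_i\eta\|^2$. For smooth $\eta$ the Bochner formula reads
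\begin{equation}\label{eq:bochner}
\sum_{i,j}\|\partial_i\bar\partial_j\eta(0)\|^2=\tfrac1{16}\|\Lap\eta\|^2.
\end{equation}
Indeed, the elements $D_i\in\mathfrak g_{\mathbb C}$ corresponding to $\partial_i$ commute, satisfy $D_i^*=-\bar D_i$, and have $[D_i,\bar D_j]\eta=0$. Hence $\|D_i\bar D_j\eta\|^2=\langle D_j\bar D_j\eta,D_i\bar D_i\eta\rangle$.

For $0<\gamma<n$, let $\varphi_\gamma$ be the spherical function with eigenvalue $\gamma(Q-\gamma)$. It is positive and decreasing in $\gamma$, and $\varphi_\gamma(r)\asymp e^{-\gamma r}$. We say that $\pi$ has \emph{decay $\gamma$} if
\[
\Av_r|\langle\pi(g)w,w'\rangle|\leq\varphi_\gamma(r)\|w\|\|w'\|\qquad\text{for all }r,w,w'.
\]
The following is a variant of the spectral radius argument of \cite{CHH}.

\begin{lem}\label{lem:decay}
Suppose $\pi$ is generated by vectors $w$ with $\Av_r|\langle\pi(g)w,w\rangle|=O(e^{-\gamma'r})$ for every $\gamma'<\gamma$. Then $\pi$ has decay $\gamma$. Tempered representations have decay $\gamma$ for all $\gamma<n$.
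\end{lem}
\begin{proof}
Decay $\gamma$ is equivalent to the bound $\|\pi(\phi)\|\leq\int\psi\varphi_\gamma$ whenever $|\phi|\leq\psi$ and $\psi\in C_c(G)$ is radial. For $w$ as in the statement and $w'\in\pi(C_c(G))w$, we have $\langle\pi(\phi^**\phi)^jw',w'\rangle\leq C(\int\psi\varphi_{\gamma'})^{2j}$ for all $j$. Such vectors $w'$ are total, so the spectral theorem gives the bound for $\gamma'$. Now let $\gamma'\to\gamma$. The bound holds for the regular representation and passes to weakly contained representations.
\end{proof}

\subsection{The Dirichlet cocycle}

Let $\D$ be the Hilbert space of holomorphic functions on $\mathbb B$ with reproducing kernel $k_w(z)=-\log(1-\langle z,w\rangle)$. We have $\|k_z-k_w\|^2=2\log\cosh d(z,w)$, as in \cite{FH74}. Thus $b(g)=k_{g0}$ is a cocycle for an orthogonal representation $\pi_0$ of $G$ on $\D$. For $g\in G^0$ it is given by $\pi_0(g)f=f\circ g^{-1}-f(g^{-1}0)$.

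We call a continuous cocycle $c$ \emph{harmonic} if $c|_K=0$ and $\int_Kc(kg)\,dk=0$ for all $g$.

\begin{lem}\label{lem:dirichlet}
\begin{enumerate}[(i)]
\item For $z,w\in\mathbb B$ we have $\langle\pi_0(g)k_z,k_w\rangle=O(e^{-|g|})$.
\item The closed span of a non-zero harmonic cocycle in a unitary representation $\pi$ contains a vector $x$ with $\liminf_r e^r\,\Av_r|\langle\pi(g)x,x\rangle|>0$.
\item There is a unital $*$-homomorphism from $C(S)$ to the Calkin algebra of $\D$ which is covariant for $\pi_0|_{G^0}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), the modulus of the coefficient is $|k_w(gz)-k_w(g0)|$. The function $k_w$ is Lipschitz on the closed ball, and $|gz-g0|=O(e^{-|g|})$.

If $c$ is harmonic, then $\psi=\|c\|^2$ is radial and $\int_K\psi(gkh)\,dk=\psi(g)+\psi(h)$. So $\psi$ is smooth with constant Laplacian, and hence is a multiple of $\log\cosh|g|$. The closed real span of $c$ is therefore a copy of $\pi_0$, and we take $x$ to be the coordinate function $z_1$. For $g\in G^0$ its coefficient is the real part of an entry of the derivative of $g^{-1}$ at $0$. This derivative has singular values $\cosh^{-2}|g|$ and $\cosh^{-1}|g|$, the latter with multiplicity $n-1$. Averaging over $K\times K$ gives (ii).

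Multiplication by $z_i$ on $\D$ is a weighted shift $M_i$ with weights $((a_i+1)/|a|)^{1/2}$ at the monomial $z^a$. Modulo compact operators these agree with the shifts on the Hardy space, so they generate $C(S)$ \cite{Co73}. Write $(g^{-1}z)_i=u_i(z)/u_0(z)$ with $u_i$ affine. Then $u_0(M)\pi_0(g)M_i-u_i(M)\pi_0(g)$ has finite rank, which proves (iii).
\end{proof}

\subsection{Induced representations}

From here until the end of Section~\ref{sec:overlap}, $\Lambda<G^0$ is a cocompact lattice and $\M$ is a subcoupling from $G$ to $\Lambda$. We let $p$ be a projection whose $\Lambda$-translates sum to $1$, and put $N=\M^\beta$, $\tau=\tau_\beta$ and $p_F=\sum_{t\in F}\beta_t(p)$.

For a unitary representation $\pi$ of $\Lambda$ on $\mathcal H$, let $\Ind\pi$ be the Hilbert space completion of $(\M\ovt\mathcal H)^\Lambda$ from \cite[Section 6.2]{IPR}. It is an $N$-bimodule with a compatible representation $\alpha$ of $G$. The vectors $w(y,f)=\sum_t\beta_t(y)\otimes\pi(t)f$, for $y\in p_F\M p_F$ with $F$ finite, are total, and
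\begin{equation}\label{eq:coeff}
\langle\alpha_gw(y,f),w(y',f')\rangle=\sum_{t\in\Lambda}\Tr(\alpha_g\beta_t(y)y'^*)\langle\pi(t)f,f'\rangle.
\end{equation}

\begin{lem}\label{lem:induce}
Let $0<\gamma<n$. If $\pi$ has a total set of vectors with $\langle\pi(t)f,f\rangle=O(e^{-\gamma|t|})$, then $\Ind\pi$ has decay $\gamma$.
\end{lem}
\begin{proof}
For $y\geq0$ as above put $a(g,t)=\Tr(\alpha_g\beta_t(y)y)\geq0$, and note that $\sum_ta(g,t)$ is bounded. Let $\kappa>n$. Since $e^{-\kappa|\cdot|}\in\ell^2\Lambda$, the sum $\sum_ta(g,t)e^{-\kappa|t|}$ is a coefficient of $\Ind\lambda_\Lambda=L^2(\M)$. This representation is tempered because $\alpha$ has a fundamental domain. H\"older's inequality gives $\Av_r\sum_ta(g,t)e^{-\gamma|t|}=O(e^{-\gamma'r})$ for $\gamma'<\gamma n/\kappa$. Let $\kappa\to n$ and apply \eqref{eq:coeff} and Lemma~\ref{lem:decay}.
\end{proof}

\subsection{Ultraproducts}

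Fix a free ultrafilter $\omega$, and let $x=(x_k)$ be a vector in an ultraproduct of representations $\Ind\pi_k$. We call $x$ \emph{continuous} if $\lim_\omega\sup_{g\in O}\|\alpha_gx_k-x_k\|\to0$ as the neighborhood $O$ shrinks to the identity. Decay bounds pass to the continuous vectors of an ultraproduct.

We call $x$ \emph{right regular} if $\lim_\omega\|x_kq_k\|=0$ for all projections $q_k\in N$ with $\lim_\omega\tau(q_k)=0$, and define left regular vectors in the same way. These sequences $(q_k)$ form a countably directed family. Hence the component of $x$ orthogonal to the right regular vectors is $(x_kq_k)$ for one of them. We call it the right singular component. This decomposition commutes with $G$ and with $L^1(G)$.

\section{A spectral gap for bounded vectors}\label{sec:gap}

For a real Hilbert space $V$, let $\F(V)$ be the $L^2$-space of the Gaussian process indexed by $V$. Regard $\D$ as a real space, put $\F=\F(\D)$, and let $\sigma$ be the Koopman representation associated to $\pi_0$. Fix positive numbers $\epsilon_k\to0$ and define representations of $\Lambda$ by $\pi_k(t)=e^{i\epsilon_kb(t)}\sigma_t$. Then $\langle\pi_k(t)1,1\rangle=(\cosh|t|)^{-\epsilon_k^2}$. Set
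\[
\mathcal P_k=(\M\ovt\B(\F))^{\beta\otimes\mathrm{Ad}\,\pi_k}.
\]
Let $\mathsf E$ denote the partial trace over $\F$, which is an operator-valued weight onto $N$. We give $\mathcal P_k$ the trace $\Tr=\tau\circ\mathsf E$. The group $G$ acts on $\mathcal P_k$ by $\alpha$. We usually suppress the index $k$.

The conjugation $JF(x)=\overline{F(-x)}$ on $\F$ commutes with $\pi_k$. It identifies the Hilbert--Schmidt operators with $\F\otimes\F$, and so identifies $L^2(\mathcal P_k)$ with $\Ind(\pi_k\otimes\pi_k)$. The flip becomes the partial transpose $x\mapsto x^{\mathsf T}$, a unitary on $L^2(\mathcal P_k)$.

Let $\K$ be the ultraproduct of the spaces $L^2(\mathcal P_k)$, and let $\K_b$ be the closure of the vectors with a representative bounded in operator norm. We write $x\approx y$ if $\lim_\omega\|x_k-y_k\|_2=0$. The projection
\[
e_0=\sum_t\beta_t(p)\otimes|\pi_k(t)1\rangle\langle\pi_k(t)1|\in\mathcal P_k
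\]
satisfies $\mathsf E(e_0)=1$ and $e_0^{\mathsf T}=e_0$. Since $\langle\pi_k(t)1,1\rangle\to1$ for each $t$, we have $\alpha_g(e_0)\approx e_0$ locally uniformly in $g$. For the same reason $ue_0u^*\approx e_0$ for every unitary $u\in N$.

\begin{prop}\label{prop:gap}
Let $v_k\in\mathcal P_k$ be $K$-fixed, with $\|v_k\|$, $\|v_k\|_2$ and $\|\nabla v_k\|_2$ bounded. Then
\[
(n-\tfrac14)\lim_\omega\|v_k(1-e_0)\|_2^2\leq\lim_\omega\|\nabla v_k\|_2^2.
\]
\end{prop}

We need two identities for tensor products. In $\F^{\otimes m}=\F(\D\otimes\mathbb R^m)$, let $P_m$ be the projection onto $\F(\D\otimes\mathbb R(1,\dots,1))$. On its kernel, $\pi_k^{\otimes m}$ has as a tensor factor the untwisted Koopman representation on $\F(\D\otimes\mathbb R^{m-1})\ominus\mathbb C$. By Lemmas~\ref{lem:dirichlet}(i) and \ref{lem:induce},
\begin{equation}\label{eq:ker}
\text{the kernel of $P_m$ in $\Ind\pi_k^{\otimes m}$ has decay $1$.}
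\end{equation}
Let $\mathsf s$ exchange the middle two factors of $\F^{\otimes4}$. The compression of the transposition $(2\,3)$ to the span of $(1,1,0,0)$ and $(0,0,1,1)$ is the projection onto $\mathbb R(1,1,1,1)$. Second quantization therefore gives
\begin{equation}\label{eq:swap}
\|P_4w\|^2=\langle\mathsf sw,w\rangle\qquad\text{if }w=(P_2\otimes P_2)w.
\end{equation}
In a $J$-real basis of $\F$, the relative tensor product $x\otimes_Nx'\in\Ind\pi_k^{\otimes4}$ has entries $x_{ij}x'_{lm}$. Summing over the indices gives
\begin{equation}\label{eq:transpose}
\langle\mathsf s(x\otimes_Nx'),x\otimes_Nx'\rangle=\Tr\big(x^*x\,(x'x'^*)^{\mathsf T}\big).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Right multiplication by $e_0$ is a projection on $\K_b$ commuting with $G$. The spectral measure of $\Lap$ at $v$ has first moment at most $\lim_\omega\|\nabla v_k\|_2^2$, and $n-\frac14=\frac12(Q-\frac12)$. So it suffices to show, for $\gamma<1/2$, that the spectral component $y$ of $v(1-e_0)$ in $[0,\gamma(Q-\gamma)]$ is zero.

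The vector $y$ is continuous and $K$-fixed, lies in $\K_b$, and satisfies $ye_0=0$ and
\begin{equation}\label{eq:slow}
\langle\alpha_gy,y\rangle\geq\varphi_\gamma(|g|)\|y\|^2.
\end{equation}
The same inequality holds for the image of $y$ under any intertwiner. By \eqref{eq:ker} we may thus take $y_k=P_2y_k$. The right regular and right singular components of $y$ inherit all these properties, since $\|qe_0\|_2^2=\tau(q)$ for projections $q\in N$. We treat them separately.

Suppose $y$ is right regular, and put $w=y\otimes_Ne_0$. The operators $\mathsf E((\alpha_ge_0-e_0)^2)$ are bounded by $4$ and tend to zero in $L^1$. Hence $w$ is continuous and has the same coefficient function as $y$. By \eqref{eq:swap} and \eqref{eq:transpose}, $\|P_4w\|=\|ye_0\|=0$. Now \eqref{eq:ker} and \eqref{eq:slow} give $y=0$.

Suppose instead that $y_k=y_kq_k$ with $\tau(q_k)\to0$. Given $0<\varepsilon<1$, choose $y'=y'q$ bounded in operator norm with $\|y-y'\|_2\leq\varepsilon$. Let
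\[
d=\big(\mathsf E(y^*y)+\mathsf E(y'^*y')+q\big)^{1/2},\quad w=yd^{-1}\otimes_Ny^*,\quad w'=y'd^{-1}\otimes_Ny'^*,
\]
with inverses taken in $qNq$. We have $\|w\|\leq\|y\|_2$ and $\|w-w'\|\leq2\varepsilon$. By \eqref{eq:transpose},
\[
|\langle\mathsf sw',w'\rangle|\leq\|d^{-1/2}y'^*y'd^{-1/2}\|_2^2\leq\|y'\|^2\tau\big(d^{-2}\mathsf E(y'^*y')\big)\leq\|y'\|^2\tau(q)\to0.
\]
So $\lim_\omega\|P_4w\|^2=O(\varepsilon)$ by \eqref{eq:swap}. On the other hand, putting $m=\mathsf E(y^*\alpha_g(y))$, we have $\langle\alpha_gw,w\rangle=\|d^{-1/2}m\,\alpha_g(d)^{-1/2}\|_2^2$. Cauchy--Schwarz gives
\[
|\langle\alpha_gy,y\rangle|^2=|\tau(m)|^2\leq\|d\|_2^2\,\langle\alpha_gw,w\rangle.
\]
Average over $|g|=r$, use \eqref{eq:ker}, pass to the limit along $\omega$, and let $\varepsilon\to0$. We obtain $\langle\alpha_gy,y\rangle=O(e^{-|g|/2})$, and \eqref{eq:slow} again gives $y=0$.
\end{proof}

\section{The Green potential of the deformation}\label{sec:green}

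Fix a non-zero $G$-invariant projection $q\in N$, and scale the trace so that $\tau(q)=1$. Put $e=qe_0q$ and $\xi=\int\phi(g)\alpha_g(e)\,dg$, where $\phi$ is a smooth, compactly supported, radial probability density. Then $\xi\approx e\approx e^2$. By Lemma~\ref{lem:induce}, the representation generated by $\xi$ has no invariant vectors. We can therefore choose positive $\delta_k\to0$ such that
\[
\eta=(\Lap+\delta_k)^{-1}\xi\qquad\text{satisfies}\qquad\delta_k\eta\approx0.
\]
Write
\[
A=1+\eta,\qquad R=A^{-1},\qquad Y_g=R^{1/2}\alpha_g(A)R^{1/2},\qquad Z_i=R^{1/2}(X_i\eta)R^{1/2}.
\]
We have $\eta=\int\mathsf G(g)\alpha_g(e)\,dg$, where $\mathsf G=(\Lap+\delta_k)^{-1}\phi$ is a positive function on $\mathbb B$. The scalar Harnack inequality and interior elliptic estimates bound the derivatives of $\mathsf G$ by multiples of $\mathsf G$. Hence $Y_g$ and its derivatives in $g$ are bounded in operator norm, uniformly in $k$ and locally uniformly in $g$.

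For each $T$ we have $\eta\geq\int_0^Te^{-\delta_kt}e^{-t\Lap}\xi\,dt\approx Te$. Operator monotonicity of the inverse then gives
\begin{equation}\label{eq:Re}
R^{1/2}e\approx0.
\end{equation}

\subsection{A Harnack inequality}

\begin{lem}\label{lem:harnack}
For each $\theta>(n+1)/2$ there is a constant $C$, independent of $k$, such that
\[
\tfrac14\sum_i\Tr(vZ_ivZ_i)\leq\theta\|v\|_2^2+C
\]
whenever $v\in L^2(\mathcal P_k)$ is a Borel function of $A$ with $0\leq v\leq A^{1/2}$.
\end{lem}
\begin{proof}
Put $T_j=R^{1/2}\partial_j\eta(0)R^{1/2}$ and $T_z=\sum z_jT_j$. The left side is $m=\sum_j\|v^{1/2}T_jv^{1/2}\|_2^2$. It is $O(\|v\|_2^2)$, so we only need to consider large $\|v\|_2$.

Fix $r<1$ and $z\in S$. The function $u(\vartheta)=R^{1/2}(1+\eta(re^{i\vartheta}z))R^{1/2}$ is positive and uniformly bounded. By \eqref{eq:bochner}, the Laplacian of $\eta$ along the disc $\{\zeta z\mid|\zeta|\leq r\}$ is bounded in $L^2$. Green's formula on this disc gives
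\[
\hat u(0)=1+R^{1/2}\varepsilon_0R^{1/2},\qquad\hat u(1)=rT_z+R^{1/2}\varepsilon_1R^{1/2},\qquad\|\varepsilon_0\|_2,\|\varepsilon_1\|_2\leq C.
\]
As $u\geq0$, we can write $\hat u(1)=\hat u(0)^{1/2}W\hat u(0)^{1/2}$ with $\|W\|\leq1$. Thus
\[
rT_z-W=(\hat u(0)^{1/2}-1)W\hat u(0)^{1/2}+W(\hat u(0)^{1/2}-1)-R^{1/2}\varepsilon_1R^{1/2}.
\]
Each term $x$ on the right is uniformly bounded. Since $vR^{1/2}\leq1$, it satisfies $\|vx\|_2\leq C$ or $\|xv\|_2\leq C$, and so $\|v^{1/2}xv^{1/2}\|_2^2\leq C\|v\|_2$. For any bounded $x$, the three lines theorem gives $\|v^{1/4}xv^{1/4}\|_4^2\leq\|x\|\,\|v^{1/2}xv^{1/2}\|_2$. Applying this to $W$ and to the three terms, we find
\begin{equation}\label{eq:four}
\|v^{1/4}T_zv^{1/4}\|_4^4\leq r^{-2}\|v^{1/2}T_zv^{1/2}\|_2^2+o(\|v\|_2^2).
\end{equation}

Put $B_j=v^{1/4}T_jv^{1/4}$, $C_1=\sum B_j^*B_j$ and $C_2=\sum B_jB_j^*$. The average over $z\in S$ of the left side of \eqref{eq:four} is $(\|C_1\|_2^2+\|C_2\|_2^2)/n(n+1)$. By Cauchy--Schwarz,
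\[
m^2\leq\Tr(vC_1)\Tr(vC_2)\leq\tfrac12\|v\|_2^2(\|C_1\|_2^2+\|C_2\|_2^2).
\]
Averaging \eqref{eq:four} therefore gives
\[
\frac{2m^2}{n(n+1)\|v\|_2^2}\leq\frac m{nr^2}+o(\|v\|_2^2).
\]
The lemma follows on taking $r$ close to $1$.
\end{proof}

\subsection{The flux through a level}

For $a\geq1$ put $H_a=(R+a^{-1})^{-1}$. Norms of sequences will now mean limits along $\omega$.

\begin{lem}\label{lem:flux}
\begin{enumerate}[(i)]
\item We have $\|1_{[a,\infty)}(A)-e\|_2\to0$ as $a\to\infty$.
\item For all $i$, $eZ_ie\approx0$ and $\sup_a\|H_a^{1/2}Z_ie\|_2<\infty$. For some $i$, $Z_ie\not\approx0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $f_a=a^{-1}H_a-(a+1)^{-1}$, a positive contraction of finite trace. We have $X_if_a=a(A+a)^{-1}(X_i\eta)(A+a)^{-1}$. Pairing $\Lap\eta=\xi-\delta_k\eta$ with $f_a$ gives
\begin{equation}\label{eq:flux}
\frac1a\sum_i\Tr(H_aZ_iH_aZ_i)=\Tr\big(f_a(\xi-\delta_k\eta)\big)\leq1.
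\end{equation}
It follows that $\|\nabla f_a\|_2^2\leq1/a$ and, taking $a=1$, that $\sum\|Z_i\|_2^2\leq4$.

The norms $\|f_a\|_2$ are bounded along $\omega$, since otherwise $f_a/\|f_a\|_2$ would contradict Proposition~\ref{prop:gap}. As $f_a=f_aq$, that proposition then gives $\|f_a(1-e)\|_2^2\leq1/a$. By \eqref{eq:Re} we also have $f_ae\approx\frac a{a+1}e$. So $\|f_a-e\|_2\to0$ as $a\to\infty$, and the same is true of $1_{[1/2,1]}(f_a)$. This proves (i). It also shows that the quantity in \eqref{eq:flux} tends to $a/(a+1)$ along $\omega$.

By (i) we have $e\approx1_{[a_k,\infty)}(A)$ for some $a_k\to\infty$. From now on we let $e$ denote this spectral projection, which commutes with $A$.

Put $v_a=e^\perp(H_a^{1/2}-(\frac a{a+1})^{1/2})$. We have $X_iH_a=H_a^{1/2}DZ_iDH_a^{1/2}$, where $D=(a/(A+a))^{1/2}$. Since $\sqrt\lambda+\sqrt\mu\geq2(\lambda\mu)^{1/4}$, it follows that
\[
\|X_iH_a^{1/2}\|_2\leq\tfrac12\|H_a^{1/4}DZ_iDH_a^{1/4}\|_2.
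\]
Here $D\leq1$, and $De\to0$ in operator norm. Proposition~\ref{prop:gap} and Lemma~\ref{lem:harnack} now give
\[
(n-\tfrac14)\|v_a\|_2^2\leq\tfrac14\sum_i\Tr\big((v_a+1)Z_i(v_a+1)Z_i\big)\leq\theta\|v_a\|_2^2+C(1+\|v_a\|_2).
\]
We can choose $\theta<n-\frac14$. Hence all three expressions are bounded independently of $a$.

Let $m$ be the sum of the joint spectral measures on $[1,\infty]^2$ of the vectors $e^\perp Z_ie^\perp\in\K$, for left and right multiplication by $A$. By monotone convergence, $\int\sqrt{\lambda\mu}\,dm<\infty$. Splitting \eqref{eq:flux} into blocks gives
\[
\frac a{a+1}=a\sum_i\|eZ_ie\|_2^2+2\sum_i\|H_a^{1/2}e^\perp Z_ie\|_2^2+\int\frac{a\lambda\mu}{(\lambda+a)(\mu+a)}\,dm.
\]
The integrand is at most $\sqrt{\lambda\mu}$, so the integral tends to zero as $a\to\infty$. The first sum must vanish, and the second term tends to $1$. This proves (ii).
\end{proof}

\subsection{The harmonic cocycle}

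The subspace $\K_0=e^\perp\K_be$ is $G$-invariant. Its vectors are right regular, because $\|e_0x\|_2=\|x\|_2$ for $x\in N$. By Lemma~\ref{lem:flux}(i), left multiplication by $R$ is injective on $e^\perp\K_b$.

\begin{prop}\label{prop:cocycle}
There is a non-zero harmonic cocycle $c:G\to q\K_0q$ whose values are continuous vectors.
\end{prop}
\begin{proof}
Put $V_g=\alpha_g(A)^{1/2}R^{1/2}$, so that $V_g^*V_g=Y_g$ and $V_{gh}=\alpha_g(V_h)V_g$. We first show that $V_ge\approx e$, locally uniformly in $g$.

We have $\alpha_g(R^{1/2})V_ge=R^{1/2}e\approx0$. Lemma~\ref{lem:flux}(i) then gives $\alpha_g(e^\perp)V_ge\approx0$, locally uniformly. Let $g_t=\exp tX$ be a group of transvections through $0$, and put $Z=R^{1/2}(X\eta)R^{1/2}$. The derivative $\dot V$ of $V_{g_t}$ at $t=0$ is obtained from $Z$ by the multiplier $\sqrt\lambda/(\sqrt\lambda+\sqrt\mu)$, where $\lambda$ and $\mu$ stand for left and right multiplication by $A$. So $\|\dot V\|_2\leq\|Z\|_2$. Moreover $\dot Ve\approx0$: on $Ze$ we have $\mu\geq a_k$, while $\|1_{[a,\infty)}(A)Ze\|_2\to0$ as $a\to\infty$. Therefore
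\[
\Big\|\frac d{dt}V_{g_t}e\Big\|_1=\|\alpha_{g_t}(\dot V)V_{g_t}e\|_1\leq\|\dot Ve\|_2\|V_{g_t}e\|_2+\|\dot V\|_2\|\alpha_{g_t}(e^\perp)V_{g_t}e\|_2\to0.
\]
Since $V_g$ is bounded, the claim follows.

By Lemma~\ref{lem:flux}(ii), $Ze=R^{1/2}\zeta$ in $\K$ for some $\zeta\in\K_0$. Using $V_g^*\alpha_g(R^{1/2})=R^{1/2}$ and integrating representatives, we get
\[
(Y_{g_1}-1)e=\int_0^1V_{g_t}^*\alpha_{g_t}(Z)V_{g_t}e\,dt\approx R^{1/2}\int_0^1\alpha_{g_t}(\zeta)\,dt.
\]
Thus there is a unique $c(g)\in\K_0$ with $R^{1/2}c(g)=(Y_g-1)e$. It satisfies $\|c(g)\|\leq C|g|$ and $c(g)=qc(g)q$. The identity $Y_{gh}=V_g^*\alpha_g(Y_h)V_g$ gives
\[
(Y_{gh}-1)e\approx(Y_g-1)e+V_g^*\alpha_g\big((Y_h-1)e\big),
\]
which is the cocycle relation for $c$. The same identity and the bound on $\|\dot V\|_2$ show that $(Y_g-1)e$ is a continuous vector. Hence so is $c(g)=\lim_aH_a^{1/2}(Y_g-1)e$.

The cocycle is non-zero because some $Z_ie$ is non-zero and $Y_g$ has bounded second derivatives. Finally, $\Lap\eta$ is bounded in operator norm, and so is $\int_K\alpha_{kg}(\eta)\,dk-\eta$ for fixed $g$. By \eqref{eq:Re}, $\int_K(Y_{kg}-1)e\,dk\approx0$. So $c$ is harmonic.
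\end{proof}

\section{Comparison of distances}\label{sec:overlap}

\begin{thm}\label{thm:overlap}
For each non-zero $G$-invariant projection $q\in N$ there is $L>0$ with
\[
\liminf_{r\to\infty}\ \Av_r\sum_{t\in\Lambda,\ ||t|-r|\leq L}\Tr\big(qpq\,\alpha_g\beta_t(p)\big)>0.
\]
\end{thm}

Replacing $\M$ by $\M\rtimes\Lambda$ does not change this statement. By \cite[Propositions 4.3 and 4.4]{IPR}, we may then assume that
\[
\M=B\ovt\B(\ell^2\Lambda),\qquad N=B\ovt L\Lambda,\qquad\alpha_g=\mathrm{Ad}(u_g)\circ(\alpha^B_g\otimes\mathrm{id}).
\]
Here $B$ is finite, $u_g\in N$ is unitary, and $\beta$ is conjugation by the right regular representation.

Let $D$ be the $L^\infty$-algebra of the Gaussian process indexed by $\D\oplus\D$, and put $\tilde N=(\M\ovt D)^\Lambda$. This is a finite von Neumann algebra, and $L^2(\tilde N)=\Ind L^2(D)=L^2(B)\otimes\ell^2\Lambda\otimes L^2(D)$. Let $\mathcal H\subset L^2(D)$ be the sum of the Wiener chaoses of degree at most $2$, and set
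\[
\K_{\rm fin}=L^2(B^\omega)\otimes\ell^2\Lambda\otimes\mathcal H\subset L^2(\tilde N^\omega)\subset L^2(\tilde N)^\omega.
\]
This subspace is an $N$-bimodule and is invariant under $\alpha^B$, so it is $G$-invariant.

\begin{lem}\label{lem:AO}
If $x\in L^2(\tilde N)^\omega$ is continuous and regular on both sides, then its component orthogonal to $\K_{\rm fin}$ generates a representation with decay $5/2$.
\end{lem}
\begin{proof}
Since $5/2<n$, Lemmas~\ref{lem:dirichlet}(i) and \ref{lem:induce} deal with the chaoses of degree at least $3$. So assume $x\in(L^2(B)\otimes\ell^2\Lambda\otimes\mathcal H)^\omega$. Its projection onto $L^2(B)^\omega\otimes\ell^2\Lambda\otimes\mathcal H$ is regular over $B$, and hence lies in $\K_{\rm fin}$. Let $\K'$ be the orthogonal complement of $L^2(B)^\omega\otimes\ell^2\Lambda\otimes\mathcal H$.

The space $\mathcal H$ embeds into a finite sum of tensor products of copies of $\D$ and $\overline\D$. For each such tensor product, the corresponding space $\K'$ is a finite sum of subspaces of two kinds. The first is annihilated by $c_0(\Lambda)$, and carries a representation of $C(S\times S)$ coming from $t\mapsto(t0,t^{-1}0)$. On the second, $c_0(\Lambda)$ acts non-degenerately and the compact operators on one tensor factor act as zero. By Lemma~\ref{lem:dirichlet}(iii) it carries a representation of $C_0(\Lambda\times S)$.

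These representations are covariant for $\Lambda\times\Lambda$ and commute with $\B(L^2B)$. Both actions are amenable, so their crossed products are nuclear \cite[Chapters 4 and 5]{BO08}. It follows that $\B(L^2B)\otimes_{\min}C^*_r(\Lambda\times\Lambda)$ acts on $\K'$.

By \cite{CH89} there are finitely supported completely contractive multipliers $m_j$ on $L\Lambda$ converging pointwise to the identity. Let $\phi$ be a finitely supported function on a cocompact lattice in the source group. On $\K'$ the operator
\[
x\mapsto\sum_g\phi(g)\,m_j(u_g)\,\alpha_g^B(x)\,m_j(u_g^*)
\]
has norm at most that of the same expression on $L^2(B)\otimes\ell^2\Lambda\otimes\ell^2\Lambda=L^2(\M)$. By complete contractivity, this is at most the norm of $\alpha(\phi)$ on $L^2(\M)$, which is $\|\lambda(\phi)\|$. On vectors that are regular on both sides we may let $j\to\infty$. So the representation in question is tempered on a lattice, hence tempered, and Lemma~\ref{lem:decay} applies.
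\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:overlap}]
Since $\F\otimes\F=L^2(D)$, we can view vectors in $\Ind(\pi_k\otimes\pi_k)$ as operators affiliated with $\M\ovt D$. The vector $e_0$ becomes the unitary $W_k=\sum_t\beta_t(p)\otimes e^{i\epsilon_k(b(t)\oplus b(t))}$, and $\Ind(\pi_k\otimes\pi_k)=W_kL^2(\tilde N)$. This identifies $\K$ with $L^2(\tilde N)^\omega$ as a right module. The action of $G$ becomes $x\mapsto s_g\alpha_g(x)$, where $s_g=W_k^*\alpha_g(W_k)$ is a unitary in $\tilde N$ with $\|s_g-1\|_2\to0$.

The orthogonal complement of $L^2(\tilde N^\omega)$ consists of the sequences with $\|x_k\|_1\to0$. The resulting decomposition is $G$-invariant, and it preserves continuity and right regularity. Let $x$ be a continuous right regular vector in this complement. Then $|x|$ is regular on both sides and orthogonal to $\K_{\rm fin}$. It is continuous by the Powers--St\o rmer inequality. Writing $x=|x^*|^{1/2}w|x|^{1/2}$ with $w$ a partial isometry, Cauchy--Schwarz gives
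\[
|\langle s_g\alpha_g(x),x\rangle|^2\leq\|x\|^2\langle\alpha_g(|x|),|x|\rangle.
\]
By Lemma~\ref{lem:AO},
\begin{equation}\label{eq:half}
\Av_r|\langle s_g\alpha_g(x),x\rangle|=O(e^{-5r/4}).
\end{equation}

By \eqref{eq:half} and Lemma~\ref{lem:dirichlet}(ii), the cocycle $c$ of Proposition~\ref{prop:cocycle} has no component in this complement. It thus takes values in $L^2(\tilde N^\omega)$, where the twist $s_g$ disappears and all vectors are regular on both sides. Lemmas~\ref{lem:AO} and \ref{lem:dirichlet}(ii) now put its values in $\K_{\rm fin}$. Since $e_0c=0$ in the original picture, they are orthogonal to $L^2(N^\omega)$, so their chaos of degree $0$ vanishes.

Take $x=qxq$ in the closed span of $c$ as in Lemma~\ref{lem:dirichlet}(ii). The representation $\Ind(\mathcal H\ominus\mathbb C)$ has decay $1$. Hence the lower bound in that lemma persists, with a smaller constant, for sequences in $\Ind(\mathcal H\ominus\mathbb C)$ close enough to $x$. We choose a finite sum of sequences $q\,w(y_k,f)\,q$, where $0\leq y_k\leq p_F$ and the vectors $f$ have mutual coefficients $O(e^{-|t|})$.

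Put $a(g,t)=\Tr(qpq\,\alpha_g\beta_t(p))$. By \eqref{eq:coeff} we obtain the first of the inequalities
\[
\Av_r\sum_ta(g,t)e^{r-|t|}\geq c_0>0,\qquad\Av_r\sum_ta(g,t)e^{2(r-|t|)}\leq C
\]
for all large $r$. The second is Lemma~\ref{lem:induce} for the representation with positive definite function $\cosh^{-2}|t|$. Also $\sum_ta(g,t)=\tau(q)$. The terms with $||t|-r|>L$ therefore contribute $O(e^{-L})$ to the first sum, and the theorem follows.
\end{proof}

\section{Horospheres and tautness}\label{sec:taut}

In this section $\M$ is a subcoupling from $G$ to $G$, and $\Z=\M^\alpha\cap\M^\beta$.

Let $Y=S\times\mathbb R$ be the space of horospheres. Here $(\xi,r)$ is centered at $\xi$ and passes through $\tanh(r)\xi$. The group $G$ acts transitively on $Y$, preserves $dy=e^{Qr}dr\,d\xi$, and commutes with the flow $(\xi,r)+t=(\xi,r+t)$. It also preserves the signed distance
\[
\ell\big((\xi,r),(\xi',r')\big)=r+r'+\log\tfrac12|1-\langle\xi,\xi'\rangle|.
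\]
Fix $y_0=(\xi_0,0)$, and let $P$ be the stabilizer of $\xi_0$. Its unipotent radical $\mathbf N$ fixes $y_0$ and acts simply transitively on $S\setminus\{\xi_0\}$. By the Howe--Moore theorem \cite{HM79}, a vector in a unitary representation that is fixed by the stabilizer of two boundary points is fixed by $G$. As $\tau_\beta$ is finite, every element of $\M$ fixed by $\alpha(P)$ and $\beta(G)$ lies in $\Z$.

\subsection{Equivariant kernels}

Let $\mathcal C$ be the algebra of bounded $\alpha$-equivariant maps $v\mapsto x_v$ from $Y$ to $\M$. By unimodularity, $\tr(x)=\tau_\alpha(\int x_v\,dv)$ is a faithful normal trace on $\mathcal C$.

\begin{defn}
A \emph{kernel} is a normal positive map $\Theta:L^\infty(Y)\to\mathcal C$ with $\tr\Theta(F)<\infty$ for $F\in C_c(Y)_+$, such that
\[
\beta_h(\Theta_v(F))=\Theta_v(F\circ h^{-1}),\qquad\Theta_{v+t}(F)=\Theta_v(F(\,\cdot+t)).
\]
\end{defn}

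\begin{lem}\label{lem:kernel}
Let $\Theta$ be a kernel. Then $\Theta_v(1)\in\Z$, and $\int\Theta_v(F)\,dv=a\int F$ for some $\tau_\alpha$-integrable $a$ affiliated with $\Z$. All unital kernels have the same restriction to $L^\infty(S)$. This restriction is multiplicative and commutes with $\Z$.
\end{lem}
\begin{proof}
The element $\Theta_{y_0}(1)$ is fixed by $\alpha(P)$ and $\beta(G)$. The map $F\mapsto\int\Theta_v(F)\,dv$ is bounded and equivariant from $L^1(Y)$ to $L^1(\M^\alpha)$. By its homogeneity under the flow, it factors through $L^1(S)$. Let $a$ be the image of the visual measure at $0$. Then $a=\int\beta_h(a)\,d\mu(h)$ for every radial probability measure $\mu$. Operator concavity and equality of traces give the same identity for $a(1+a)^{-1}\in L^2$, which is therefore invariant. So all visual measures have image $a$, and they span a dense subspace of $L^1(S)$.

Suppose $\Theta$ is unital. The form $\tr(\Theta(F)\Theta(F'))$ is given by an invariant measure on $Y\times Y$ whose first marginal is a multiple of $dy$. Its conditional measure at $y_0$ is finite and $\mathbf N$-invariant, so it is carried by $\{\xi_0\}\times\mathbb R$. Hence $\Theta(1_A)\Theta(1_{S\setminus A})=0$ for Borel $A\subset S$, and $\Theta(1_A)$ is a projection. Applying this to the average of two unital kernels shows that they agree on $L^\infty(S)$. For the last claim, compare $\Theta$ with $u\Theta u^*$ for unitaries $u\in\Z$.
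\end{proof}

\begin{lem}\label{lem:PS}
There is a kernel for which $\Theta_v(1)$ has support $1$.
\end{lem}
\begin{proof}
Choose a cocompact lattice $\Lambda<G^0$. In the copy of $L^\infty(G)$ given by $\beta$, let $p$ be the indicator of a relatively compact fundamental domain for $\Lambda$. Put $z=\iint\phi(g)\phi(h)\alpha_g\beta_h(p)\,dg\,dh$, with $\phi$ as in Section~\ref{sec:green}, and
\[
\theta_{g0}(f)=\int_Gf(h0)\,\alpha_g\beta_h(z)\,dh,\qquad f\in C_b(\mathbb B).
\]
These maps are positive, equivariant, uniformly bounded, and uniformly norm continuous in the point $g0$. Let $\iota_t(\xi,r)=\tanh(r+t)\xi$, for $r>-t$. Using a translation invariant mean in $t\to\infty$, define the weak$^*$ limit
\[
\Theta_v(F)=\operatorname{LIM}_t\theta_{\iota_tv}(F\circ\iota_t^{-1}),\qquad F\in C_c(Y).
\]
We have $d(g\iota_tv,\iota_tgv)\to0$ locally uniformly in $(g,v)$, which gives equivariance under $\alpha$ and $\beta$. Invariance of the mean gives equivariance under the flow. Volume on $\mathbb B$, pulled back by $\iota_t$, is asymptotic to a constant times $e^{Qt}dy$. So \eqref{eq:unfold} and lower semicontinuity give $\tr\Theta(F)\leq C\int F$ for $F\geq0$. The null sets of $\Theta_v$ are preserved by $G$, so $\Theta_v$ extends normally to $L^\infty(Y)$.

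Let $q\in\Z$ be a non-zero projection. If $F\geq0$ equals $1$ on $S\times[-L',L']$ with $L'$ large, Theorem~\ref{thm:overlap} bounds $\Tr(qzq\,\theta_{\iota_ty_0}(F\circ\iota_t^{-1}))$ away from zero for large $t$. Hence $q\Theta_v(1)q\neq0$.
\end{proof}

By a maximality argument, it suffices to construct $E$ in some non-zero corner $q\M q$ below any given non-zero projection of $\Z$. We compress $\Theta$ by suitable spectral projections in $\Z$ and conjugate by $\Theta_v(1)^{-1/2}$. Until the end of Lemma~\ref{lem:commute} we may thus assume that \emph{$\tau_\alpha$ is finite, and there is a unital kernel for which $a$ is bounded and invertible}. Beyond this we use only that both actions have cutoffs of finite trace. That property passes to corners and is symmetric in $\alpha$ and $\beta$.

\begin{lem}\label{lem:height}
There is a unital multiplicative kernel $\Phi$ which commutes with $\Z$ and satisfies $\int\Phi_v(F)\,dv=\int F$.
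\end{lem}
\begin{proof}
Consider $h=\Theta_{y_0}(e^{-Qr})$ in the extended positive cone. It commutes with $\Theta_{y_0}(L^\infty(S))$ and has trivial kernel. Integrating along the flow in Lemma~\ref{lem:kernel} gives
\[
\int_S\Theta_{(\xi,0)}(fe^{-Qr})\,d\xi=a\int_Sf,\qquad f\in L^\infty(S)_+.
\]
The projection onto the infinite part of $h$ lies in $\Z$, so it vanishes by this formula. Define a self-adjoint operator $\mathbf r$ by $e^{-Q\mathbf r}=a^{-1/2}ha^{-1/2}$. Let $\Phi_{y_0}$ be the joint functional calculus of $\Theta_{y_0}|_{L^\infty(S)}$ and $\mathbf r$. For $g\in G$ the difference $r\circ g-r$ is a function on $S$, so $\Phi_{y_0}$ transforms under $\alpha(P)$ and $\beta(G)$ as $\Theta_{y_0}$ does. It therefore extends to a kernel, and the displayed formula gives $\int\Phi_v(F)\,dv=\int F$.

Conjugation by $e^{i\lambda\mathbf r}$ takes $\Z$ to elements fixed by $\alpha(P)$ and $\beta(G)$, so it is a flow on $\Z$. Suppose this flow is non-trivial. Then some non-zero $u\in\Z$ has spectrum in $[t,\infty)$ with $t>0$, so that $\Phi(1_{r<t})u=\Phi(1_{r<t})u\Phi(1_{r<0})$. Taking norms in $L^2(\mathcal C)$ gives $e^{Qt}\tau_\alpha(uu^*)\leq\tau_\alpha(u^*u)$, which is absurd.
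\end{proof}

Define the transpose $\Psi$ of $\Phi$ by
\begin{equation}\label{eq:Psi}
\int\Psi_y(F')F(y)\,dy=\int\Phi_v(F)F'(v)\,dv.
\end{equation}
It is a unital kernel with the roles of $\alpha$ and $\beta$ exchanged, and $\int\Psi_y(F')\,dy=\int F'$. The formula $U(F\otimes\zeta)(v)=\Phi_v(F)\zeta$ defines an isometry of $L^2(Y)\otimes L^2(\M)$, with $U^*(F'\otimes\zeta)(y)=\Psi_y(F')\zeta$.

\begin{lem}\label{lem:unitary}
The kernel $\Psi$ is multiplicative and $U$ is unitary.
\end{lem}
\begin{proof}
Let $\Psi'$ be obtained from $\Psi$ by Lemma~\ref{lem:height}. The elements $\Psi_{y_0}(e^{i\lambda r})\Psi'_{y_0}(e^{-i\lambda r})$ are fixed by $\alpha(G)$ and $\beta(P)$ and commute with $\Z$. So they lie in the center of $\Z$. Positivity of $\Psi$ and equivariance under the flow show that they form a positive definite function of $\lambda$. Hence $\Psi_y=\int\Psi'_{y+t}\,d\mu(t)$ for a probability measure $\mu$ with values in that center, and $\int e^{-Qt}d\mu=1$.

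It follows that $UU^*$ is the Fourier multiplier along the flow with symbol $|\int e^{-Qt/2+i\lambda t}d\mu(t)|^2$. In almost every fiber over the center, this symbol is continuous and is non-zero at $\lambda=0$. Since $UU^*$ is a projection, the symbol is identically $1$. Thus $U$ is unitary and $\mu=\delta_0$.
\end{proof}

In particular, $U(F\otimes1)U^*$ is multiplication by $v\mapsto\Phi_v(F)$, and $U^*(F\otimes1)U$ is multiplication by $y\mapsto\Psi_y(F)$.

\begin{lem}\label{lem:double}
Every $x\in\M$ fixed by $\alpha(P)$ and $\beta(P)$ lies in $\Z$.
\end{lem}
\begin{proof}
The map $F\otimes a\mapsto a\Phi(F)$ is an isometry from $L^2(Y)\otimes L^2(\M^\alpha)$ to $L^2(\mathcal C)$. We claim that it is onto. Let $x'\in\mathcal C\Phi(C_c(Y))$, so that $\int x_v'^*x_v'\,dv$ is bounded, and let $(F_j)$ be an orthonormal basis of $L^2(Y)$ in $C_c(Y)$. Since $U$ is unitary, $x'=\sum_j\Phi(F_j)a_j$ in $L^2(\mathcal C)$, where $a_j=\int\Phi_v(F_j)^*x'_v\,dv\in\M^\alpha$. Such $x'$ are dense, and taking adjoints proves the claim.

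View $x$ as an element of $\mathcal C$ fixed by the flow. The map $F\mapsto x\Phi(F)$ is bounded and right $L^\infty(Y)$-linear, so it is multiplication by some $\hat x\in L^\infty(Y;L^2(\M^\alpha))$. This function is invariant under the flow and is $P$-equivariant. As $P$ is transitive on $S\setminus\{\xi_0\}$, the Howe--Moore theorem shows that $\hat x$ is constant with $\beta$-invariant value. Hence $x\in\Z$.
\end{proof}

\subsection{Commutativity}

\begin{lem}\label{lem:commute}
The operators $\Phi_v(F)$ generate an abelian algebra $L^\infty(\Omega)$. If $\Phi_v(F)=F\circ\phi_v$ with $\phi_v:\Omega\to Y$, then $\ell(\phi_v,\phi_{v'})=\ell(v,v')$ almost surely, for all $v,v'\in Y$.
\end{lem}
\begin{proof}
The unitary groups $\Phi_{y_0}(e^{i\lambda\ell(\cdot,y_0)})$ and $\Psi_{y_0}(e^{i\lambda\ell(y_0,\cdot)})$ transform by the same character of $P\times P$. By Lemma~\ref{lem:double}, their ratio is $e^{i\lambda c}$ for a self-adjoint $c$ affiliated with the center of $\Z$. Since $c$ commutes with $\Phi$, $\Psi$ and $U$, we can carry it as a parameter.

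For $\kappa\in C_c(\mathbb R)$, write $\kappa(y,y')=\kappa(\ell(y,y'))$ and $\kappa^c(y,y')=\kappa(\ell(y,y')+c)$. By equivariance,
\begin{equation}\label{eq:star}
\Phi_v(\kappa(\cdot,y))=\Psi_y(\kappa^c(v,\cdot))\qquad\text{for all }v,y\in Y.
\end{equation}
Consequently, multiplication by $y\mapsto\Phi_v(\kappa(\cdot,y))$ is the operator $U^*\kappa^c(v,\cdot)U$.

Given $\kappa_1,\kappa_2,\kappa_3\in C_c(\mathbb R)$ and $x\in Y$, let $T(x)$ be the operator on $L^2(Y)$ with integral kernel $\kappa_1(x,y)\kappa_2(y,y')\kappa_3(y',x)$. Define $T^c(x)$ in the same way from the $\kappa_i^c$. For $x=y_0$ we use coordinates $(s,u)\in\mathbb R\times\mathbf N$ on $Y$, where $s=\ell(\cdot,y_0)$. The measure is then a multiple of $e^{Qs}ds\,du$, and the integral kernel is
\begin{equation}\label{eq:T}
\kappa_1(s)\,\kappa_2\big(s+s'+\ell_0(u^{-1}u')\big)\,\kappa_3(s'),
\end{equation}
where $e^{\ell_0/2}$ is a homogeneous norm on $\mathbf N$. So these operators are bounded.

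Fix $v\in Y$ and put $\hat T=(\mathrm{id}\otimes\Phi_v)(T(\cdot))\in\B(L^2Y)\ovt\M$. We claim that
\begin{equation}\label{eq:intertwine}
U\hat T=T^c(v)U.
\end{equation}
For $F\in C_c(Y)$, the vector $\hat T(F\otimes\zeta)$ is obtained by applying the multiplication operator $U^*\kappa_1^c(v,\cdot)U$ to the bounded function
\[
\int F(y')\,\kappa_2(\cdot,y')\otimes\Phi_v(\kappa_3(y',\cdot))\zeta\,dy'.
\]
Multiply this function by $\chi\in C_c(Y)$ so that it lies in $L^2$, apply $U$, and let $\chi\uparrow1$. Using \eqref{eq:star}, the multiplicativity of $\Psi$, and \eqref{eq:Psi}, we get
\begin{align*}
U\hat T(F\otimes\zeta)(v')&=\kappa_1^c(v,v')\int F(y')\,\Phi_{v'}(\kappa_2(\cdot,y'))\,\Phi_v(\kappa_3(y',\cdot))\zeta\,dy'\\
&=\kappa_1^c(v,v')\int F(y')\,\Psi_{y'}\big(\kappa_2^c(v',\cdot)\kappa_3^c(\cdot,v)\big)\zeta\,dy'\\
&=\kappa_1^c(v,v')\int\kappa_2^c(v',v'')\kappa_3^c(v'',v)\,\Phi_{v''}(F)\zeta\,dv''.
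\end{align*}
This proves \eqref{eq:intertwine}. Flowing by $c/2$ shows that $T^c(v)$ is $e^{-Qc/2}$ times a unitary conjugate of $T(v)\otimes1$. Comparing norms in \eqref{eq:intertwine} on each spectral subspace of $c$ gives $c=0$.

Let $\mathcal T$ be the von Neumann algebra generated by the operators $T(y_0)$. Each of its elements commutes with the stabilizer of $y_0$, and so extends to an equivariant field $T(\cdot)$. By normality, \eqref{eq:intertwine} holds for all $T\in\mathcal T$. The functions \eqref{eq:T} span a dense subspace of $C_c(\mathbb R^3)$ in the variables $(s,s',\ell_0)$. Hence $\mathcal T$ contains $1\otimes\mathcal R$, where $\mathcal R$ is generated by the convolutions on $\mathbf N$ with the functions $\kappa\circ\ell_0$.

These functions include an approximate identity, so the Plancherel trace is semi-finite on $\mathcal R$. The dilations of $\mathbf N$ act continuously on $\mathcal R$ and scale this trace. A minimal projection would be equivalent to its small dilates, so there is none. We may thus choose unitaries $w_j\in\mathcal R$ tending weakly to $0$. They commute with left convolutions, and $1_C\lambda(\psi)$ is compact for compact $C\subset\mathbf N$ and $\psi\in C_c(\mathbf N)$. So $1_Cw_j\to0$ strongly.

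It follows that for every bounded strongly continuous operator-valued function $f$ on $S$, and every $x\in Y$ with center $\xi$,
\begin{equation}\label{eq:push}
w_j(x)^*\,f\,w_j(x)\to1\otimes f(\xi)\quad\text{strongly}.
\end{equation}
Let $f\in C(S)$. By \eqref{eq:push} and dominated convergence, $\hat w_j^*(f\otimes1)\hat w_j\to1\otimes\Phi_v(f)$. By \eqref{eq:intertwine}, conjugation by $U$ turns this sequence into $w_j(v)^*\,\Phi_\bullet(f)\,w_j(v)$, where $\Phi_\bullet(f)$ is multiplication by $v'\mapsto\Phi_{v'}(f)$. By \eqref{eq:push} again, the new sequence also tends to $1\otimes\Phi_v(f)$. So $\Phi_v(f)$ commutes with $U$, and hence with every $\Phi_{v'}(F)$.

The algebra $L^\infty(Y)$ is generated by $C(S)$ and the functions $\kappa(\cdot,y_0)$. By \eqref{eq:star}, the images of the latter under all the $\Phi_v$ lie in the abelian algebra $\Psi_{y_0}(L^\infty(Y))$. This proves commutativity.

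Finally, $U$ commutes with $L^\infty(\Omega)$, so it conjugates multiplication by $y\mapsto\kappa(\phi_v,y)$ to multiplication by $v'\mapsto\kappa(\phi_v,\phi_{v'})$. We saw above that the result is $\kappa(v,\cdot)$. This gives the last assertion for almost every $v'$, and then for every $v'$ by continuity in measure.
\end{proof}

We return to an arbitrary subcoupling from $G$ to $G$.

\begin{lem}\label{lem:unique}
Suppose $E$ is equivariant as in Theorem~\ref{thm:taut}. Let $\Theta:C(S)\to\M$ be unital, positive, $\beta(G^0)$-equivariant and $\alpha(P\cap G^0)$-invariant. Then $\Theta(f)=\int f(g\xi_0)\,dE(g)$. Consequently $E$ is the only $G^0\times G^0$-equivariant projection-valued measure on $G$, and it commutes with all $G^0\times G^0$-invariant elements of $\M$.
\end{lem}
\begin{proof}
By \eqref{eq:unfold}, $\Tr\circ E$ is $\tau_\beta(1)$ times Haar measure. So $\Tr(E(A)\Theta(f))$ defines a Radon measure on $G\times S$. In the coordinates $(g,g^{-1}\xi)$, its restriction to each component of $G$ is the product of Haar measure with a finite $\mathbf N$-invariant measure on $S$. The latter is carried by $\xi_0$, which gives the formula. The other claims follow because an isometry is determined by its action on $S$.
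\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:taut}]
Only existence remains, and we may work in a corner where Lemma~\ref{lem:commute} applies. Choose a countable dense set $S_0\subset S$, and let $\psi(\xi)$ be the center of $\phi_{(\xi,0)}$. Put $\varrho(\xi,\xi')=|1-\langle\xi,\xi'\rangle|^{1/2}$. Almost surely there is a positive function $m$ on $S_0$ with
\[
\varrho(\psi\xi,\psi\xi')=m(\xi)m(\xi')\varrho(\xi,\xi').
\]
Comparing with two fixed points shows that $m$ is bounded above and below. So $\psi$ extends to an embedding of $S$ into itself that preserves cross-ratios. By Bourdon's theorem \cite{Bo96}, such a map is induced by a unique isometry $\mathbf g\in G$. The map $\mathbf g:\Omega\to G$ is measurable, and by continuity $\Phi_{(\xi,0)}(f)=f(\mathbf g\xi)$ for every $\xi\in S$ and $f\in C(S)$. Then $E(A)=1_A(\mathbf g)$ has the required equivariance.
\end{proof}

Applying \eqref{eq:unfold} to $E(A)$ for each of the two actions, we also obtain
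\begin{equation}\label{eq:covol}
\tau_\alpha(1)=\tau_\beta(1)
\end{equation}
for every subcoupling from $G$ to $G$.

\section{Rigidity for groups and embeddings}

Let $\M$ be as in Theorem~\ref{thm:main}, and put $\M_0=(L^\infty(G)\ovt\M)^\Gamma$. It carries commuting actions of $G$ and $\Lambda$, with covolumes $\Tr(p_\Gamma)$ and $\vol(G/\Gamma)\Tr(p_\Lambda)$. As in \cite[Section 5]{IPR}, $(\M_0\ovt\M_0)^\Lambda$ is a subcoupling from the first copy of $G$ to the second. Let $E$ be its projection-valued measure. We write $E_{ij}$ for the copy of $E$ in legs $i$ and $j$ of $\M_0\ovt\M_0\ovt\M_0$.

\begin{lem}\label{lem:legs}
The measures $E_{12}$ and $E_{13}$ commute.
\end{lem}
\begin{proof}
The algebra $\M'=(\M_0\ovt\M_0^{G^0}\ovt\M_0)^\Lambda$ is a subcoupling from the first copy of $G$ to the third, and it contains $E_{13}$. By Lemma~\ref{lem:unique}, $E_{12}(G^0)$ commutes with $E_{13}$. Symmetrically, $E_{13}(G^0)$ commutes with $E_{12}$.

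Put $\Phi^i_\xi(f)=\int f(g\xi)\,dE_{1i}(g)$. For $\xi\in S$, let $\chi_j(\cdot,\xi)\in L^2(\mathbb B)$ be the normalized indicator of the $1$-neighborhood of the segment $[j,2j]$ on the ray from $0$ to $\xi$. Define unital completely positive maps
\[
\Pi_j(a)=\int_{\mathbb B}\Phi^2_{\xi_0}(\chi_j(z,\cdot))\,a\,\Phi^2_{\xi_0}(\chi_j(z,\cdot))\,dz,
\]
and let $\Pi$ be a pointwise weak$^*$ limit. The supports of the functions $\chi_j(z,\cdot)$ shrink uniformly, so the range of $\Pi$ commutes with $\Phi^2_{\xi_0}$. For each $g$ we have $\sup_\xi\|\chi_j(g\,\cdot,g\xi)-\chi_j(\cdot,\xi)\|_2\to0$, so $\Pi\circ\Phi^3_{\xi_0}$ takes values in $\M'$. By Lemma~\ref{lem:unique} it equals $\Phi^3_{\xi_0}$. Hence $\Phi^2_\xi$ and $\Phi^3_\xi$ commute for $\xi=\xi_0$, and then for every $\xi$ by equivariance.

For a holomorphic polynomial $f$ and $z\in\overline{\mathbb B}$, put
\[
f_i(z)=\int_{G^0}f(gz)\,dE_{1i}(g)+\int_{G\setminus G^0}\overline{f(gz)}\,dE_{1i}(g).
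\]
This is a bounded holomorphic function with normal values, and it is strongly continuous up to the boundary. The commutator $[f_2(z),f'_3(z)]$ vanishes on $S$, hence on $\mathbb B$. By Fuglede's theorem, $[f_2(z),f'_3(w)^*]$ vanishes when $z=w$. It is holomorphic in $z$ and antiholomorphic in $w$, so it vanishes identically. The operators $f_i(z)$ and $E_{1i}(G^0)$ generate the same algebra as $E_{1i}$, and one more use of Fuglede's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:legs}, the slices $(\mathrm{id}\otimes\psi)(E(A))$, for $\psi\in(\M_0)_*$, generate an abelian algebra $L^\infty(\Omega)\subset\M_0$. It is invariant under $G\times\Lambda$. By uniqueness the flip takes $E(A)$ to $E(A^{-1})$, so $E$ has values in $L^\infty(\Omega\times\Omega)$. Thus $E$ is given by a $\Lambda$-invariant map $F:\Omega\times\Omega\to G$ with $F(gx,hy)=hF(x,y)g^{-1}$. Uniqueness in $\M'$ gives $F(y,z)F(x,y)=F(x,z)$ almost everywhere.

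We conclude as in \cite{Fu99}. For generic $x_0$, the map $\kappa=F(x_0,\cdot)$ is $G$-equivariant, and $F(x,y)=\kappa(y)\kappa(x)^{-1}$. Invariance of $F$ shows that $\rho(s)=\kappa(sx)^{-1}\kappa(x)$ does not depend on $x$, so $\rho:\Lambda\to G$ is a homomorphism. The embedding $f\mapsto f\circ\kappa$ is a fundamental domain for $G$. By \eqref{eq:unfold}, for $f\in C_c(G)_+$,
\[
\Tr(p_\Gamma)\int_Gf=\tau_\Lambda\Big(\sum_{s\in\Lambda}f(\kappa(\cdot)\rho(s))\Big).
\]
The sum is therefore finite almost everywhere, so $\rho$ has finite kernel and discrete image. The formula extends to Borel functions $f\geq0$. Taking the indicator of a fundamental domain for $\rho(\Lambda)$ gives
\[
\Tr(p_\Gamma)\vol(G/\rho(\Lambda))=|\ker\rho|\vol(G/\Gamma)\Tr(p_\Lambda).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
The $\ell^2$-Betti numbers of lattices in $G$ are proportional to their covolumes \cite{Ga02}, and an extension by a finite group divides them by its order. This gives the first assertion. A factorial self-coupling of $L\Gamma$ is a self-coupling of $\Gamma$ with the same index, by the proof of \cite[Theorem 1.5]{IPR}. Inducing to $G\times G$ and using \eqref{eq:covol} shows that this index is $1$.
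\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Lattices in $G$ are ICC by the Borel density theorem. Let $\mathcal H$ be the bimodule of the embedding, and let $R$ be the hyperfinite II$_1$ factor. By the construction in \cite[Section 7]{IPR}, the conjugation actions on $R\ovt\B(\mathcal H)$ have fundamental domains of traces $\dim_{L\Gamma}\mathcal H$ and $t$. If the first dimension is infinite, the fundamental domain exists because $\mathcal H\cong\ell^2\Gamma\otimes\ell^2$. Inducing and applying \eqref{eq:covol} gives
\[
\vol(G/\Lambda)\dim_{L\Gamma}\mathcal H=t\vol(G/\Gamma).
\]
So $\Lambda$ is a lattice and $\dim_{L\Gamma}\mathcal H$ is finite.

Let $E$ be the measure for the induced subcoupling. For $f\in C_0(G)$, the element $\int f\,dE$ is a norm continuous function on $G\times G$, by equivariance. Evaluating at the identity gives a $\Gamma\times\Lambda$-equivariant projection-valued measure $E_0$ on $G$ with values in $R\ovt\B(\mathcal H)$. By Lemma~\ref{lem:unique} it commutes with $R$, so its values lie in $\B(\mathcal H)$.

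The projections $E_0(A)$ with $\Lambda A=A$ generate an abelian subalgebra of $(L\Lambda)^t$ normalized by $\Gamma$. By \cite[Theorem 1.4]{PV14}, a diffuse amenable subalgebra of an amplification of $L\Lambda$ has amenable normalizer. Our subalgebra therefore has no diffuse part. Thus $E_0$ is atomic, and $\mathcal H=\bigoplus_{g\in G}\mathcal H_g$, where $(\gamma,s)$ takes $\mathcal H_g$ to $\mathcal H_{sg\gamma^{-1}}$. We have
\[
t=\sum_{g\in\Lambda\backslash G}\dim\mathcal H_g,\qquad\dim_{L\Gamma}\mathcal H=\sum_{g\in G/\Gamma}\dim\mathcal H_g.
\]
So $t$ is an integer and each $\mathcal H_g$ is finite-dimensional. Only finitely many double cosets $\Lambda g\Gamma$ occur, and each is a finite union of left cosets and of right cosets. The summand belonging to $\Lambda g\Gamma$ is induced from the stabilizer of $g$, which is the subgroup in the statement.
\end{proof}

\section{Open problems}\label{sec:problems}

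\begin{problem}
Does Theorem~\ref{thm:taut} hold for $n=2$? Sections~\ref{sec:gap} and \ref{sec:green} apply, since $(n+1)/2<n-1/4$ in that case too. The obstacle is \eqref{eq:half}. Our argument gives any exponent below $n/2$ there, and an exponent greater than $1$ is needed.
\end{problem}

\begin{problem}
Are real hyperbolic lattices of dimension at least four rigid for von Neumann equivalence? We know no substitute for Lemma~\ref{lem:harnack} in the absence of a K\"ahler structure.
\end{problem}

\begin{problem}
Describe the embeddings of $L\Gamma$ into the factors of lattices in $PU(m,1)$ for $m>n$. In this setting Lemma~\ref{lem:induce} loses a factor $n/m$ in the decay.
\end{problem}

\end{document}
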